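\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{TheoQ}{Theorem (quasi-Riemann hypothesis)}
\numberwithin{equation}{section}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\one}{{\mathbf 1}}

\begin{document}
\title[Almost primes with factors in arbitrary sets]
{Small gaps between almost primes with prime factors in arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cA$ be any set of primes whose lower relative density in dyadic
intervals exceeds $1/2$. We prove that almost all intervals
$(x,x+(\log x)^{C}]$ contain a product $pq$ with $p,q\in\cA$ and $p<q<2p$.
The constant $1/2$ is best possible. The proof rests on an improvement of the
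mean value theorem for Dirichlet polynomials with arbitrary bounded
coefficients: for a polynomial of length $N$, the small values contribute
negligibly to the fourth moment up to height $N^2(\log N)^{-C}$. We also prove
a weaker result of this kind for a product of two polynomials of unequal
lengths.
\end{abstract}

\maketitle

\section{Introduction}

In 1943, Selberg \cite{Se} deduced from the Riemann hypothesis that almost all
intervals $(x,x+(\log x)^{2+\epsilon}]$ contain primes. Questions on gaps have
often been answered first for $E_2$-numbers, that is, for products of two
distinct primes. For the smallest gaps, Goldston, Graham, Pintz and
Y{\i}ld{\i}r{\i}m \cite{GGPY} proved that two $E_2$-numbers infinitely often
differ by at most $26$, and they later reduced this to $6$ \cite{GGPY2}.
Bounded gaps between primes followed in the work of Zhang \cite{Zh} and
Maynard \cite{May}; see \cite{St} for one of the recent improvements.

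The $E_2$-numbers counted in \cite{GGPY} have two large prime factors, and
their distribution in progressions comes from a theorem of Motohashi
\cite{Mo1}. Such theorems depend on bilinear structure and hardly at all on
the coefficients. A convolution of two sequences of comparable length
satisfies the Bombieri-Vinogradov theorem as soon as one of the sequences does
not correlate with characters. Our objective is to prove a theorem of the same
generality for very short intervals, and so to bound the \emph{typical} gap
between $E_2$-numbers whose factors are large and arbitrarily restricted.

When one prime factor is allowed to be tiny, much is known. After work of
Motohashi \cite{Mo2}, Wolke \cite{Wo}, Harman \cite{Ha} and Ter\"av\"ainen
\cite{Te}, it was shown by Matom\"aki and Ter\"av\"ainen \cite{MT} that almost
all intervals of length $(\log x)^{2.1}$ contain $E_2$-numbers. These
arguments, like the theorem of Matom\"aki and Radziwi{\l}{\l} \cite{MR},
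extract a factor smaller than the length of the interval. When there is no
such factor, the usual tools are large value estimates for Dirichlet
polynomials, such as that of Guth and Maynard \cite{GM}, and these need
intervals whose length is a fixed power of $x$. The Riemann hypothesis, of
which a proof has just been announced \cite{RH}, handles products of
unrestricted primes. It gives no pointwise bound for a sum over an arbitrary
set of primes.

For a set $\cA$ of primes in $(N,2N]$, define the relative density
\begin{equation*}
d(\cA)=\frac1{\log 2}\sum_{p\in\cA}\frac{\log p}{p}.
\end{equation*}

\begin{theorem}\label{T:1}
Fix $\epsilon$ with $0<\epsilon\le1$. Let $\cA,\cB$ be sets of primes in
$(N,2N]$ with $d(\cA)+d(\cB)\ge1+\epsilon$. Then for all
$x\in[2N^2,(2+\epsilon/2)N^2]$ outside a set of measure $o(N^2)$, the interval
\begin{equation*}
(x,\,x+(\log x)^{3502}]
\end{equation*}
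contains a number $pq$ with $p\in\cA$, $q\in\cB$ and $p\ne q$. The estimate is
uniform in $\cA$ and $\cB$.
\end{theorem}

Letting $N$ run through a geometric progression gives the following.

\begin{corollary*}
Let $\cA$ be a set of primes with
$\liminf_{N\to\infty}d(\cA\cap(N,2N])>1/2$. Then almost all intervals
$(x,x+(\log x)^{3502}]$ contain a number $pq$ with $p,q\in\cA$ and $p<q<2p$.
\end{corollary*}

The constant $1/2$ cannot be lowered. For $\kappa<1/4$, the primes with
$\|\log p/\log2\|<\kappa$ have density $2\kappa$, and products of two of them
avoid all $x$ with $\|\log x/\log 2\|\ge2\kappa$.

From now on $\alpha$ and $\beta$ are arbitrary complex sequences, bounded by
$1$ and supported on $(M,2M]$ and $(N,2N]$ respectively, where $M\le N$ and
$N$ is large. We write
\begin{equation*}
A(t)=\frac1M\sum_m\alpha(m)m^{it},\qquad B(t)=\frac1N\sum_n\beta(n)n^{it}.
\end{equation*}
The short interval counterpart of the bilinear Bombieri-Vinogradov theorem is
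as follows.

\begin{theorem}\label{T:2}
Let $M=N$ and $0<\eta\le1/\log N$. Suppose that $|A(t)|\le\eta$ for
$|t|\le N^2$. If $\eta^{-701}\le h\le N^2$, then
\begin{equation*}
\int_0^\infty\Bigl|\sum_{x<mn\le x+hx/N^2}\alpha(m)\beta(n)\Bigr|^2\,
\frac{dx}{x}\ll\eta^{1/2}h^2 .
\end{equation*}
\end{theorem}

To see the difficulty, let $M=N$ and $T\le N^2/\log N$. Orthogonality gives
$\int_{-T}^T|A|^4\,dt\ll1$, and this bound does not improve as $T$ decreases,
because a single large value may account for the whole integral. One has to
exclude the possibility that a great many small values do the same.
Theorems \ref{T:1} and \ref{T:2} will be derived from the next result, which
is the main theorem of the paper.

\begin{theorem}\label{T:3}
Let $M=N$, $0<\eta\le1/\log N$ and $1\le T\le\eta^{700}N^2$. Then
\begin{equation*}
\int_{|t|\le T,\ |A(t)|\le\eta}|A(t)|^4\,dt\ll\eta .
\end{equation*}
\end{theorem}

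Thus any power of $\log N$ can be saved at a height $N^2(\log N)^{-C}$, and a
power of $N$ can be saved at height $N^{2-\epsilon}$. For factors of unequal
lengths we obtain a smaller saving, of the same shape as the one in
\cite{MR} but with no multiplicativity assumed.

\begin{theorem}\label{T:4}
Let $\log N\le H\le M\le N$ and $T=MN/H$. Then
\begin{equation*}
\int_{|t|\le T,\ |A(t)B(t)|\le(\log N)^{-2}}|A(t)B(t)|^2\,dt
\ll\frac{\log\log N}{\log H}.
\end{equation*}
\end{theorem}

These results fall short of the central aims of \cite{GGPY}. They do not lower
any of the known bounds for the smallest gaps, and they say nothing about an
individual shift. The saving in Theorem \ref{T:4} is too small to detect
primes, so Theorem \ref{T:1} is confined to factors of equal size. We have not
tried to optimize the exponents.

Apart from classical estimates we use one recent result.

\begin{TheoQ}[OpenAI \cite{OAI}; see also \cite{Liu}]
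The Riemann zeta-function has no zeros with $\Re s>7/8$.
\end{TheoQ}

It enters only through Lemma \ref{L:primes}, and any fixed zero-free
half-plane would serve, with other exponents.

The proof of Theorem \ref{T:3} runs as follows. If the small values contribute
much, then $\overline{\alpha(m)}\alpha(n)$ correlates with $\phi(n/m)$ for
some function $\phi$ with a uniformly small Mellin transform. We group the
integers $n$ by the class of $bn$ modulo $am$, where $a$ and $b$ are small
auxiliary primes. Two applications of Cauchy's inequality, with a switch to
the complementary divisor in between, remove all the coefficients. What is
left is an average of $\phi$ over the rectangles $ay/b$, $a'y/b$, $ay/b'$,
$a'y/b'$. Since $a^{it}$ and $b^{it}$ oscillate, this average is controlled by
the Mellin transform of $\phi$. The auxiliary primes thus do the work of the
small prime factors that $m$ and $n$ lack.

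The grouping by $bn$ and the switch of divisors are modelled on the
amplification argument of Duke, Friedlander and Iwaniec \cite{DFI} for
Kloosterman fractions. The average over rectangles is a box norm in the sense
of Gowers. The extraction of prime factors in Section \ref{S:4} follows K\'atai
\cite{Ka}, with Ramar\'e's weights as in \cite{MR}. The deduction of
Theorem \ref{T:1} follows Green's transference method \cite{Gr}, of which a
multiplicative form appears in \cite{MT2}.

\medskip
{\it Notation:} We write $L=\log N$ and $X=MN$, and $m\sim M$ means
$M<m\le2M$. The parameters $T,H\ge1$ are always related by $TH=X$. The
distance from a real number $u$ to the nearest integer is $\|u\|$, and $\tau$
is the divisor function. The letters $a,b,p$ denote primes. We use
$\bE_{a\sim P}$ for the average over primes $a\sim P$ with weights $w(a)$
proportional to $(\log a)/a$ and of total mass $1$; thus
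$w(a)\asymp(\log P)/P$.

A function $\phi$ on $(0,\infty)$ has \emph{type} $U$ if
\begin{equation}\label{E:type}
\phi(y)=\int_{-U}^{U}c(t)y^{it}\,dt
\end{equation}
with $c$ square integrable. Norms of $\phi$ refer to the measure $dy/y$, so
that $\|\phi\|_2^2=2\pi\|c\|_2^2$. We put
\begin{equation*}
\cL(\phi)=\frac1X\sum_{m,n}\overline{\alpha(m)}\beta(n)\phi(n/m)
=\int c(t)\overline{A(t)}B(t)\,dt .
\end{equation*}
Implied constants are absolute unless a dependence is indicated.

\section{Preliminary Lemmas}

\begin{lemma}\label{L:primes}
Let $f$ have bounded variation and support in $[-2,2]$. For $P\ge20$ and real
$t$,
\begin{equation*}
\sum_p\frac{\log p}{p}f\Bigl(\log\frac pP\Bigr)\Bigl(\frac pP\Bigr)^{it}
=\int f(u)e^{itu}\,du+O_f\bigl(P^{-1/9}\log(|t|+2)\bigr).
\end{equation*}
In particular,
\begin{equation}\label{E:osc}
|\bE_{a\sim P}\,a^{it}|^2\ll(1+t^2)^{-1}+P^{-2/9}\log^2(|t|+2).
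\end{equation}
\end{lemma}

\begin{proof}
The partial fraction expansion and the quasi-Riemann hypothesis give
$(\zeta'/\zeta)(s)+1/(s-1)\ll\log(|\Im s|+2)$ for $0.88\le\Re s\le2$. Apply
Perron's formula to $-(\zeta'/\zeta)(s-it)$, truncated at a height in
$[x,x+2]$ that differs from $|t|$ by at least $1$, and move the contour to
$\Re s=0.88$. After removing prime powers we get, for $x\ge2$,
\begin{equation*}
\sum_{p\le x}p^{it}\log p=\frac{x^{1+it}}{1+it}
+O\bigl(x^{8/9}\log(|t|+2)\bigr).
\end{equation*}
(If the pole is not crossed, the main term is $O(1)$.) The lemma follows by
partial summation.
\end{proof}

The next lemma says that the ratios $n/m$ do not cluster at scale $1/T$.

\begin{lemma}\label{L:ratios}
Among the pairs $m\sim M$, $n\sim N$, at most $8X/H$ have $(m,n)>H$. Any
interval of length $1/T$ contains $\log(n/m)$ for only $O(H)$ of the other
pairs. If $\psi$ has type $4T$, then
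\begin{equation}\label{E:sample}
\frac1X\sum_{m\sim M}\sum_{n\sim N}|\psi(n/m)|^2
\ll\|\psi\|_2^2+\frac{\|\psi\|_\infty^2}{H}.
\end{equation}
The assumption $M\le N$ is not needed here.
\end{lemma}

\begin{proof}
At most $4X/g^2$ pairs have $(m,n)=g$, which gives the first claim. For two
such pairs, the quotient of their ratios is a quotient of distinct integers
not exceeding $4X/g^2$. Their values of $\log(n/m)$ therefore differ by at
least $g^2/(4X)$. The count in the second claim is thus at most
$\sum_{g\le H}(1+4H/g^2)\ll H$.

Put $\psi_1(u)=\psi(e^u)$. On an interval $I$ of length $1/T$ we have
$\sup_I|\psi_1|^2\le T\int_I|\psi_1|^2+2\int_I|\psi_1\psi_1'|$, and
$\|\psi_1'\|_2\le4T\|\psi_1\|_2$ by Plancherel's theorem. Summing over a
partition of the line shows that the pairs with $(m,n)\le H$ contribute
$\ll HTX^{-1}\|\psi\|_2^2$ to \eqref{E:sample}. The remaining pairs are
estimated trivially.
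\end{proof}

We now represent the contribution of the small values by a bounded test
function.

\begin{lemma}\label{L:test}
We have
\begin{equation}\label{E:basic}
\int_{-T}^T|A(t)B(t)|^2\,dt\ll1+L/H.
\end{equation}
If $8/H\le\lambda\le1$, then there is a function $\phi$ of type $2T$ such
that, with $c$ as in \eqref{E:type} and $\delta=\|c\|_2^2$,
\begin{gather}
\|c\|_\infty\le2\lambda,\qquad\|\phi\|_\infty\ll1/\lambda,\qquad\delta\ll1,
\qquad\delta\ll|\cL(\phi)|+L/H,\label{E:test1}\\
\int_{|t|\le T,\ |A(t)B(t)|\le\lambda}|A(t)B(t)|^2\,dt\ll\delta+L/H.
\label{E:test2}
\end{gather}
\end{lemma}

\begin{proof}
Write
\begin{equation*}
\overline{A(t)}B(t)=\frac1X\sum_{m,n}\overline{\alpha(m)}\beta(n)(n/m)^{it}
=D_1(t)+D_2(t),
\end{equation*}
where $D_1$ contains the terms with $(m,n)\le H$. By Lemma \ref{L:ratios},
$|D_2|\le8/H$. Distinct frequencies $\log(n/m)$ in $D_2$ differ by at least
$H^2/(4X)\ge1/(4T)$, and a pair with $(m,n)=g$ shares its ratio with at most
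$2g$ pairs. The mean value theorem for well-spaced frequencies gives
\begin{equation}\label{E:D2}
\int_{-2T}^{2T}|D_2|^2\,dt\ll\frac{T}{X^2}\sum_{g\le2M}\frac{X}{g^2}\,g
\ll\frac LH .
\end{equation}

Let $V$ be the continuous function that is $1$ on $[-T,T]$, vanishes outside
$[-2T,2T]$ and is linear in between. Then
$\int V(t)e^{itu}\,dt\ll T/(1+T^2u^2)$, so Lemma \ref{L:ratios} shows that
\begin{equation*}
\phi_0(y):=\int V(t)\overline{D_1(t)}y^{it}\,dt\ll\frac{TH}{X}=1 .
\end{equation*}
Hence
\begin{equation}\label{E:D1}
\int V|D_1|^2\,dt=\frac1X\sum_{(m,n)\le H}\overline{\alpha(m)}\beta(n)
\phi_0(n/m)\ll1 .
\end{equation}
Together with \eqref{E:D2}, this proves \eqref{E:basic}.

Take $c=V\overline{D_1}$ where $|D_1|\le2\lambda$, and $c=0$ elsewhere. By
\eqref{E:D1}, $\delta\ll1$ and
$\|\phi-\phi_0\|_\infty\le\lambda^{-1}\int V|D_1|^2\,dt\ll1/\lambda$. Since
$V^2\le V$,
\begin{equation*}
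\delta\le\int cD_1\,dt=\cL(\phi)-\int cD_2\,dt
\le|\cL(\phi)|+O\bigl((\delta L/H)^{1/2}\bigr),
\end{equation*}
and \eqref{E:test1} follows. On the domain of integration in \eqref{E:test2}
we have $|D_1|\le2\lambda$, so $|D_1|=|c|$ there. Thus \eqref{E:test2} follows
from \eqref{E:D2}.
\end{proof}

For $P,Q\ge20$ define
\begin{equation}\label{E:box}
\Psi_{a,a'}(y)=\bE_{b\sim Q}\,\phi(ay/b)\overline{\phi(a'y/b)},\qquad
\Box_{P,Q}(\phi)=\bE_{a,a'\sim P}\|\Psi_{a,a'}\|_2^2 .
\end{equation}

\begin{lemma}\label{L:box}
Let $\phi$ have type $2T$, let $\delta=\|c\|_2^2$, and let $P,Q\ge Z\ge20$.
Then $\Psi_{a,a'}$ has type $4T$, and
\begin{equation*}
\Box_{P,Q}(\phi)\ll\delta\Bigl(\|c\|_\infty^2
+Z^{-2/9}L^2\bigl(\delta+\|\phi\|_\infty^2\bigr)\Bigr).
\end{equation*}
\end{lemma}

\begin{proof}
Put $\xi=Z^{-2/9}L^2$ and $c_s(t)=c(t+s)\overline{c(t)}$. Then
\begin{equation*}
\phi(ay)\overline{\phi(a'y)}=\int_{-4T}^{4T}\gamma_{a,a'}(s)y^{is}\,ds,
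\qquad\gamma_{a,a'}(s)=a^{is}\int c_s(t)(a/a')^{it}\,dt .
\end{equation*}
The average over $b$ multiplies $\gamma_{a,a'}(s)$ by $\bE_b\,b^{-is}$. By
Plancherel's theorem and \eqref{E:osc},
\begin{equation*}
\|\Psi_{a,a'}\|_2^2\ll\int\frac{|\gamma_{a,a'}(s)|^2}{1+s^2}\,ds
+\xi\delta\|\phi\|_\infty^2 .
\end{equation*}
Using \eqref{E:osc} again, we have for every $s$
\begin{align*}
\bE_{a,a'}|\gamma_{a,a'}(s)|^2
&=\iint c_s(t)\overline{c_s(t')}\,\bigl|\bE_a\,a^{i(t-t')}\bigr|^2\,dt\,dt'\\
&\ll\|c_s\|_2^2+\xi\|c_s\|_1^2\le\delta\|c\|_\infty^2+\xi\delta^2 .\qedhere
\end{align*}
\end{proof}

Our last preliminary lemma shows that the residue class of a lattice point is
nearly independent of its slope, even when the slope is known almost exactly.

\begin{lemma}\label{L:lattice}
Let $\rho$ be a function on $\bZ^2$ that is periodic modulo $q$, is bounded by
$1$ and has mean value $\rho_0$. Let $\Omega\subseteq[N,2N]^2$ be convex. Let
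$\Xi$ be a function on $\{x_1/x_2:x\in\Omega\}$ that is bounded by $1$ and has
Lipschitz constant at most $U$, where $U\ge4$. Then
\begin{equation*}
\sum_{x\in\Omega\cap\bZ^2}\rho(x)\Xi(x_1/x_2)
=\rho_0\int_\Omega\Xi(x_1/x_2)\,dx+O\bigl(qNU^{1/2}\log U\bigr).
\end{equation*}
\end{lemma}

\begin{proof}
Let $Q=\lceil U^{1/2}\rceil$. We may assume that $qQ\le N$. Take consecutive
Farey fractions $r/s<r'/s'$ of order $Q$ in $[1/2,3]$. The points of the
positive quadrant with slope in $[r/s,r'/s')$ form the cone
\begin{equation*}
\{u(r,s)+v(r',s'):u>0,\ v\ge0\}.
\end{equation*}
Cut it into the cells $iq<u\le(i+1)q$, $jq\le v<(j+1)q$, where $i,j\ge0$. As
$(r,s)$ and $(r',s')$ form a basis of $\bZ^2$, each cell has area $q^2$, and
its lattice points form a complete residue system modulo $q$.

The cells have diameter $O(qQ)$. Those which meet $\Omega$ without lying
inside it therefore contribute $O(qQN)$ in total to the sum and to the
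integral. If $x,x'$ belong to one cell inside $\Omega$, then
\begin{equation*}
\Bigl|\frac{x_1}{x_2}-\frac{x_1'}{x_2'}\Bigr|=\frac{|uv'-u'v|}{x_2x_2'}
\le\frac{q(u+v)}{N^2}\le\frac{2q}{N}\Bigl(\frac1s+\frac1{s'}\Bigr),
\end{equation*}
since $us+vs'\le2N$. The part of $\Omega$ in the cone has area $O(N^2/(ss'))$,
and $\max(s,s')>Q/2$. Hence the total error from these cells is
\begin{equation*}
\ll UqN\sum_{\text{cones}}\frac{1}{Q\min(s,s')^2}
\ll\frac{UqN}{Q}\sum_{s\le Q}\frac{s}{s^2}\ll qNU^{1/2}\log U.\qedhere
\end{equation*}
\end{proof}

\section{Proof of Theorem \ref{T:3}}

In this section $M=N$. The main step is the following inequality, which makes
no use of the zeta-function.

\begin{lemma}\label{L:amp}
Suppose that $R\ge L$ and $H\ge R^{30}$. If $\phi$ has type $2T$ and
$|\phi|\le K$, then
\begin{equation*}
|\cL(\phi)|^2\ll(\log R)^3\bigl(\Box_{R^2,R^3}(\phi)^{1/2}+K^2/R\bigr).
\end{equation*}
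\end{lemma}

\begin{proof}
Throughout, $a,a',\tilde a\sim R^2$ and $b,b',\tilde b,\tilde b'\sim R^3$,
while $m,n,n'\sim N$. Note that $N\ge H^{1/2}\ge R^{15}$.

{\it Removal of the coefficients.} For every $a$,
\begin{equation*}
N^2\cL(\phi)=\sum_m\overline{\alpha(m)}\sum_{r\bmod am}\bE_b
\sum_{\substack{n\\ bn\equiv r\ (\mathrm{mod}\ am)}}\beta(n)\phi(n/m).
\end{equation*}
There are $O(aN^2)$ pairs $(m,r)$. We apply Cauchy's inequality to these and
then average over $a$ to get
\begin{equation}\label{E:CS1}
|\cL(\phi)|^2\ll\frac1{N^2}\,\bE_{a,b,b'}\;a
\sum_{\substack{m,n,n'\\ am\mid k}}
\beta(n)\overline{\beta(n')}\phi(n/m)\overline{\phi(n'/m)},
\qquad k=bn-b'n'.
\end{equation}

Consider first the terms with $b=b'$. If $b\nmid m$, then $am\mid n-n'$, so
$n=n'$. There are $O(N/b)$ multiples $m$ of $b$, and for each of them and each
$n$ there are $O(b/a)$ choices of $n'$. The inner sum thus has $O(N^2)$ terms,
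and the contribution to \eqref{E:CS1} is
$\ll K^2R^2\max w(b)\ll K^2(\log R)/R$.

If $b\ne b'$ and $k=0$, then $b'\mid n$ and $n$ determines $n'$. These terms
contribute $O(K^2/R)$.

In the remaining terms $k=a\ell m$ with $1\le|\ell|\le4R$. Interchanging
$(b,n)$ and $(b',n')$ shows that $\ell$ and $-\ell$ give conjugate sums. We
use $\ell$ as a variable in place of $m$. For $\ell\ge1$, set
\begin{align*}
W_{a,b,b'}(n,n')&=\one_{a\ell N<k\le2a\ell N}\,
\phi(a\ell n/k)\overline{\phi(a\ell n'/k)},\\
Y_\ell(n,n')&=\bE_{a,b,b'}\,\one_{b\ne b'}\,a\ell\,\one_{a\ell\mid k}\,
W_{a,b,b'}(n,n').
\end{align*}
A second application of Cauchy's inequality gives
\begin{equation}\label{E:CS2}
|\cL(\phi)|^2\ll\frac{K^2\log R}{R}+\sum_{\ell\le4R}\frac{S_\ell^{1/2}}{\ell},
\qquad S_\ell=\frac1{N^2}\sum_{n,n'}|Y_\ell(n,n')|^2 .
\end{equation}

{\it Separation of the congruences.} Fix $\ell$ and expand the square in
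$S_\ell$, marking the second set of variables with a tilde. For each choice of
the six primes, the sum over $(n,n')$ has the form treated in
Lemma \ref{L:lattice}. The inequalities for $n,n',k,\tilde k$ define a convex
set. The weight
$a\tilde a\ell^2\one_{a\ell\mid k}\one_{\tilde a\ell\mid\tilde k}$ is $O(R^6)$
and has period $a\tilde a\ell\ll R^5$. The product of the four values of
$\phi$ depends only on $z=n/n'$, because $n'/k=1/(bz-b')$ and
$n/k=z/(bz-b')$. Since $bz-b'\ge R^2/2$, the logarithms of these two
quantities have derivatives $O(R)$. By Bernstein's inequality,
$|y\phi'(y)|\le2TK$. The product therefore has Lipschitz constant $O(K^4TR)$.

The error in $S_\ell$ from Lemma \ref{L:lattice} is
$\ll K^4R^{11}(R/H)^{1/2}L\ll K^4R^{-2}$. Thus
\begin{equation}\label{E:dec}
S_\ell=\frac1{N^2}\int_N^{2N}\!\!\int_N^{2N}\|Y\|^2\,dn\,dn'+O(K^4R^{-2}).
\end{equation}
Here, for fixed real $n$ and $n'$, $Y$ is the periodic function
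\begin{equation*}
Y(\nu,\nu')=\bE_{a,b,b'}\,\one_{b\ne b'}\,a\ell\,
\one_{a\ell\mid b\nu-b'\nu'}\,W_{a,b,b'}(n,n')
\end{equation*}
on $\bZ^2$, and $\|Y\|^2$ is its mean square.

{\it Estimation of $\|Y\|$.} Let $C_q$ denote the Ramanujan sum, so that
$d\,\one_{d\mid j}=\sum_{q\mid d}C_q(j)$. Since $a>\ell$, the divisors of
$a\ell$ are the numbers $q_0$ and $aq_0$ with $q_0\mid\ell$. Hence
$Y=\sum_qY^{(q)}$, where
\begin{gather*}
Y^{(q)}(\nu,\nu')=\bE_{b,b'}\,\one_{b\ne b'}\,C_q(b\nu-b'\nu')\,G_q(b,b'),\\
G_{q_0}(b,b')=\bE_aW_{a,b,b'},\qquad G_{aq_0}(b,b')=w(a)W_{a,b,b'} .
\end{gather*}
As $(b,b')=1$, the function $C_q(b\nu-b'\nu')$ is a sum of at most $q$
distinct characters of $\bZ^2$, each of order exactly $q$. The $Y^{(q)}$ are
therefore orthogonal. Moreover, the inner product of $C_q(b\nu-b'\nu')$ and
$C_q(\tilde b\nu-\tilde b'\nu')$ lies between $0$ and $q$, and it vanishes
unless $b\tilde b'\equiv\tilde bb'\pmod q$. We have $(b,q)=1$ and $q\le8R^3$,
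so for given $b,b',\tilde b$, the primes $\tilde b'$ satisfying this
congruence have total weight $O((\log R)/q)$. By the inequality
$2|G\tilde G|\le|G|^2+|\tilde G|^2$ and symmetry,
\begin{equation*}
\|Y^{(q)}\|^2\ll(\log R)\,\bE_{b,b'}|G_q(b,b')|^2 .
\end{equation*}
Summing over $q$, we obtain
\begin{equation}\label{E:Ynorm}
\|Y\|^2\ll\tau(\ell)(\log R)\Bigl(\bE_{b,b'}|\bE_aW_{a,b,b'}|^2
+\frac{K^4\log R}{R^2}\Bigr).
\end{equation}

{\it Evaluation of the integral.} For fixed $b,b'$, change variables from
$(n,n')$ to $k$ and $y=\ell b'n'/k$. Then
\begin{equation*}
W_{a,b,b'}=\one_{a\ell N<k\le2a\ell N}\,\phi\bigl(a(y+\ell)/b\bigr)
\overline{\phi(ay/b')},\qquad dn\,dn'=\frac{k}{\ell bb'}\,dk\,dy .
\end{equation*}
The integrand vanishes outside the rectangle $\ell R^2N\le k\le4\ell R^2N$,
$R/4\le y\le4R$. On this rectangle $N^{-2}\,dn\,dn'\ll(dk/k)(dy/R)$. By
positivity we may extend the integral to the whole rectangle, which does not
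depend on $b$ or $b'$. For fixed $k$ and $y$, opening the square and averaging
over $b$ and $b'$ gives
\begin{equation*}
\bE_{b,b'}|\bE_aW_{a,b,b'}|^2
\le\bE_{a,a'}\bigl|\Psi_{a,a'}(y+\ell)\Psi_{a,a'}(y)\bigr| ,
\end{equation*}
with $\Psi_{a,a'}$ as in \eqref{E:box}. Both $y$ and $y+\ell$ lie in
$[R/4,8R]$. Consequently
\begin{equation*}
\frac1{N^2}\iint\bE_{b,b'}|\bE_aW_{a,b,b'}|^2\,dn\,dn'\ll\Box_{R^2,R^3}(\phi).
\end{equation*}
From \eqref{E:dec} and \eqref{E:Ynorm} we now have
\begin{equation*}
S_\ell\ll\tau(\ell)(\log R)^2\bigl(\Box_{R^2,R^3}(\phi)+K^4R^{-2}\bigr).
\end{equation*}
The lemma follows from \eqref{E:CS2}, since
$\sum_{\ell\le4R}\tau(\ell)/\ell\ll(\log R)^2$.
\end{proof}

We can now prove Theorem \ref{T:3}. It suffices to treat $T=\eta^{700}N^2$,
so that $H=\eta^{-700}$. Take $\beta=\alpha$ and $\lambda=\eta^2$ in
Lemma \ref{L:test}, and put $R=\eta^{-23}$. Then $R\ge L$, $H\ge R^{30}$ and
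$R^{-4/9}L^2\le\eta^8$. Since $\|c\|_\infty\le2\eta^2$ and
$\|\phi\|_\infty\ll\eta^{-2}$, Lemma \ref{L:box} gives
$\Box_{R^2,R^3}(\phi)\ll\eta^4\delta$. By \eqref{E:test1} and
Lemma \ref{L:amp},
\begin{equation*}
\delta^2\ll(\log1/\eta)^3\bigl(\eta^2\delta^{1/2}+\eta^{19}\bigr).
\end{equation*}
Therefore $\delta\ll\eta^{4/3}(\log1/\eta)^2\ll\eta$, and the theorem follows
from \eqref{E:test2}.

\section{Proof of Theorem \ref{T:4}}\label{S:4}

Here the primes $a$ and $b$ are found among the factors of $n$ and $m$. Put
$\theta=\log L/\log H$, and note that $\theta\ge1/L$. By \eqref{E:basic}, we
may assume that $H\ge L^{1000}$. Take $\phi$ from Lemma \ref{L:test} with
$\lambda=L^{-2}$. By \eqref{E:test2}, it is enough to prove that
$\delta\ll\theta$.

Let $Z=L^{100}$, and choose $Z'=2^jZ$ with $H^{1/8}<Z'\le H^{1/4}$. Let
$\omega(n)$ be the number of prime divisors of $n$ in $(Z,Z']$. By an upper
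bound sieve, only $O(\theta X)$ pairs $m\sim M$, $n\sim N$ have
$\omega(m)\omega(n)=0$. By Cauchy's inequality and \eqref{E:sample}, their
contribution to $\cL(\phi)$ is
\begin{equation}\label{E:exc}
\ll\theta^{1/2}(\delta+L^4/H)^{1/2}.
\end{equation}

The other pairs contribute $\sum_{P,Q}\cL_{P,Q}$, where $P$ and $Q$ run over
$Z,2Z,\dots,Z'/2$ and
\begin{equation*}
\cL_{P,Q}=\frac1X\sum_{m',n'}\sum_{a\sim P}\sum_{b\sim Q}
\frac{\overline{\alpha(bm')}}{\omega(bm')}\,
\frac{\beta(an')}{\omega(an')}\,\phi\Bigl(\frac{an'}{bm'}\Bigr).
\end{equation*}
If $|u(a)|\le1$ and $|v(b)|\le1$, then two applications of Cauchy's inequality
give
\begin{equation*}
\bigl|\bE_{a\sim P}\bE_{b\sim Q}\,u(a)v(b)\phi(ay/b)\bigr|^4
\le\bE_{a,a'\sim P}|\Psi_{a,a'}(y)|^2 .
\end{equation*}
We use this for each of the $O(X/(PQ))$ pairs with $M/(2Q)<m'\le2M/Q$ and
$N/(2P)<n'\le2N/P$. By H\"older's inequality,
\begin{equation*}
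|\cL_{P,Q}|\ll\frac1{\log P\log Q}\Bigl(\frac{PQ}{X}\,\bE_{a,a'}
\sum_{m',n'}|\Psi_{a,a'}(n'/m')|^2\Bigr)^{1/4}.
\end{equation*}
The pairs $(m',n')$ lie in four dyadic boxes. To each we apply
\eqref{E:sample} with the same $T$, so that $H$ is replaced by a number which
is at least $H/(4PQ)\ge H^{1/2}$. The expression in parentheses is then
\begin{equation*}
\ll\Box_{P,Q}(\phi)+L^8H^{-1/2}\ll L^{-4}\delta+L^8H^{-1/2}
\end{equation*}
by Lemma \ref{L:box}. Also $\sum_P1/\log P\ll\log L$. Combining these
estimates with \eqref{E:test1} and \eqref{E:exc}, we find that
\begin{equation*}
\delta\ll(\theta\delta)^{1/2}+L^{-1}(\log L)^2\delta^{1/4}+L^{-2}.
\end{equation*}
Hence $\delta\ll\theta+L^{-4/3}(\log L)^{8/3}\ll\theta$, as required.

\section{Proofs of Theorems \ref{T:1} and \ref{T:2}}

We begin with Theorem \ref{T:2}. Let $T=\eta^{700}N^2$. By Plancherel's
theorem, the integral to be estimated is
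\begin{equation*}
\ll\int|A(t)B(t)|^2\min(h^2,N^4t^{-2})\,dt .
\end{equation*}
By Theorem \ref{T:3}, $\int_{-T}^T|A|^4\,dt\ll\eta$, and by \eqref{E:basic},
$\int_{-T}^T|B|^4\,dt\ll1$. The range $|t|\le T$ therefore contributes
$O(\eta^{1/2}h^2)$. Twisting the coefficients shows that \eqref{E:basic} holds
on every interval of length $2T$. Hence the range $|t|>T$ contributes
$\ll N^4T^{-2}=\eta^{-1400}\le\eta^2h^2$. This proves Theorem \ref{T:2}.

For Theorem \ref{T:1}, take $\eta=L^{-5}$ and $T=N^2L^{-3500}$, and set
\begin{equation*}
F(t)=\sum_{p\in\cA}\frac{\log p}{p}\,p^{it},\qquad
G(t)=\sum_{q\in\cB}\frac{\log q}{q}\,q^{it}.
\end{equation*}
Then $F\ll1$, and $F=2LA$ for a sequence $\alpha$ bounded by $1$.

{\it The values of $F$.} By Theorem \ref{T:3}, the points with $|A|\le\eta$
contribute $O(1/L)$ to $\int_{-T}^T|F|^4\,dt$. Let $\cS$ be any $1$-spaced set
of points in $[-T,T]$ at which $|A|>\eta$. The function $|A|$ has Lipschitz
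constant at most $1$, so \eqref{E:basic} gives $|\cS|\ll\eta^{-5}=L^{25}$.
Let $f$ be a fixed non-negative smooth function that is supported in $[-2,2]$
and equals $1$ on $[0,1]$. Following Hal\'asz and Montgomery, we use Cauchy's
inequality and then Lemma \ref{L:primes} to get
\begin{align*}
\Bigl(\sum_{t\in\cS}|F(t)|^2\Bigr)^2
&\ll\sum_p\frac{\log p}{p}f\Bigl(\log\frac pN\Bigr)
\Bigl|\sum_{t\in\cS}\overline{F(t)}p^{it}\Bigr|^2\\
&\ll\sum_{t,t'\in\cS}|F(t)F(t')|\Bigl(\frac1{1+(t-t')^2}+N^{-1/9}L\Bigr)
\ll\sum_{t\in\cS}|F(t)|^2 .
\end{align*}
Thus $\sum_{t\in\cS}|F(t)|^2\ll1$. It follows that the integral of $|F|^2$
over the points of $[-T,T]$ with $|A|>\eta$ is $O(1)$.

Fix $\lambda$ with $0<\lambda\le\epsilon/20$, and let $N$ be large in terms of
$\lambda$. By the above and the same argument for $G$,
\begin{equation}\label{E:restr}
\int_{|t|\le T,\ |F|\le\lambda}|F|^4\,dt\ll\lambda^2,\qquad
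\int_{-T}^T(|F|^4+|G|^4)\,dt\ll1 .
\end{equation}
Furthermore, there are $t_1,\dots,t_J\in[-T,T]$, with $J\ll\lambda^{-2}$, such
that every $t\in[-T,T]$ with $|F(t)|>\lambda$ lies within $1$ of some $t_j$.

{\it A smoothing kernel.} For $0<\kappa\le\lambda$, let
\begin{equation*}
\Gamma(\kappa)=\{u\in[-\lambda,\lambda]:\|t_ju/2\pi\|\le\kappa
\text{ for all }j\}.
\end{equation*}
By the pigeonhole principle, $\Gamma(\kappa)$ has measure at least
$\lambda\lceil1/\kappa\rceil^{-J}$. Let $\sigma$ be the probability density
proportional to
\begin{equation*}
\one_{|u|\le\lambda}\prod_{j\le J}\cos^{2k}(t_ju/2).
\end{equation*}
This expression is at least $\cos^{2kJ}(\pi\kappa)$ on $\Gamma(\kappa)$ and at
most $\cos^{2k}(\pi\lambda)$ outside $\Gamma(\lambda)$. Choose $\kappa$ with
$\cos^J(\pi\kappa)>\cos(\pi\lambda)$, and then choose $k$ large in terms of
$\lambda$. The mass of $\sigma$ outside $\Gamma(\lambda)$ is then at most
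$\lambda$, and the normalizing factor is $O_\lambda(1)$. Hence
\begin{equation}\label{E:sigma}
\hat\sigma(t):=\int\sigma(u)e^{itu}\,du=1+O(\lambda)
\qquad\text{if }|t|\le T\text{ and }|F(t)|>\lambda .
\end{equation}

Define
\begin{equation*}
g_1(u)=\sum_{p\in\cA}\frac{\log p}{p}\sigma(u-\log p),\qquad
g_2(u)=\sum_{q\in\cB}\frac{\log q}{q}\sigma(u-\log q).
\end{equation*}
These functions are supported in $[\log N-\lambda,\log2N+\lambda]$, and
$\int(g_1+g_2)\ge(1+\epsilon)\log2$. On its support, $\sigma$ is a combination
of $O_\lambda(1)$ exponentials with coefficients $O_\lambda(1)$ and
frequencies $O_\lambda(T)$. Extending the sums to all primes and applying
Lemma \ref{L:primes} with $P=e^u$, we get $0\le g_i\le1+o(1)$.

Let $I=[\log2N^2,\log2N^2+\epsilon/4]$. For $u\in I$, the functions $g_1(v)$
and $g_2(u-v)$ are supported in a common interval of length
$\log2+2\lambda+\epsilon/4$. Integrating the inequality
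$g_1g_2\ge g_1+g_2-1-o(1)$ over this interval gives
\begin{equation}\label{E:lower}
(g_1*g_2)(u)\ge\epsilon\log2-2\lambda-\epsilon/4-o(1)\ge\epsilon/4
\qquad(u\in I).
\end{equation}

{\it Completion of the proof.} Let $\Phi(u)=(1-\cos Tu)/(\pi Tu^2)$ be the
Fej\'er kernel, whose Fourier transform is $\max(0,1-|t|/T)$. Put
\begin{equation*}
r(u)=\sum_{p\in\cA}\sum_{q\in\cB}\frac{\log p\log q}{pq}\,\Phi(u-\log pq),
\qquad r_0=g_1*g_2*\Phi .
\end{equation*}
By \eqref{E:lower} and positivity, $r_0\ge\epsilon/10$ on $I$. By Plancherel's
theorem, \eqref{E:sigma}, \eqref{E:restr} and Cauchy's inequality,
\begin{equation*}
\int|r-r_0|^2\,du\ll\int_{-T}^T|FG|^2\,|1-\hat\sigma^2|^2\,dt\ll\lambda .
\end{equation*}
Thus $r\ge\epsilon/20$ on $I$, apart from a set of measure
$O(\lambda/\epsilon^2)$. Since $r$ does not depend on $\lambda$, and $\lambda$
may be taken arbitrarily small, this set has measure $o(1)$.

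The terms of $r(u)$ with $p=q$ or with $|u-\log pq|>L/T$ have total integral
$O(1/L)$. So for all $u\in I$ outside a set of measure $o(1)$, there are
distinct primes $p\in\cA$ and $q\in\cB$ with $|u-\log pq|\le L/T$. With
$x=\exp(u-2L/T)$ we then have
\begin{equation*}
x<pq\le x\exp(3L/T)\le x+(\log x)^{3502}.
\end{equation*}
These values of $x$ cover $[2N^2,(2+\epsilon/2)N^2]$ apart from a set of
measure $o(N^2)$. This completes the proof of Theorem \ref{T:1}.

\end{document}
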